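\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\calclayout

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
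\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{Supp}

\title[Indivisibility beyond the square root]{Indivisibility of ray class groups of real quadratic fields beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq 5$ and $\ell\equiv 1 \pmod p$ be primes. Consider the discriminants $\Delta$ of the real quadratic fields in which $\ell$ splits and whose ray class group of modulus $\ell$ has minus part of order prime to $p$. Lecouturier and Maire showed that if there is one such $\Delta$, then there are $\gg\sqrt X/\log X$ of them up to $X$. We prove, with no hypothesis, that $\sum_{\Delta\leq X}\Delta^{-1/2}\geq X^{1/4-\varepsilon}$ for all large $X$. It follows that the number of $\Delta\leq X$ is at least $X^{3/4-\varepsilon}$ on a set of $X$ of lower logarithmic density at least $1/3$. The main ingredient is a general theorem: a holomorphic modular form of half-integral weight has at least $X^{3/4-\varepsilon}$ non-zero coefficients modulo an odd prime up to any large $X$, unless these coefficients are confined to finitely many square classes. We give an application to the quadratic twists of $X_0(11)$.
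\end{abstract}

\maketitle

\section*{Introduction}

Let $p\geq 5$ be a prime. According to Cohen and Lenstra \cite{CL}, a positive proportion of quadratic fields should have class number prime to $p$. Kohnen and Ono \cite{KO} found $\gg \sqrt X/\log X$ such imaginary fields with discriminant at most $X$ in absolute value, and Ono \cite{Ono} and Byeon \cite{Byeon} did the same for real fields. Their method attaches to an auxiliary prime $s$ a modular form of half-integral weight and level $O(s)$, and Sturm's bound then gives one field of discriminant $O(s^2)$. This accounts for the exponent $\frac12$, which also appears in the recent work of Ho\`ang \cite{Hoang} on CM extensions.

Lecouturier and Maire \cite{LM} carried the question over to ray class groups. Let $\ell\equiv1\pmod p$ be a prime, and let $K$ be a real quadratic field of discriminant $\Delta$. Write $h^-_\ell(\Delta)$ for the order of the minus part, under $\Gal(K/\Q)$, of the ray class group of $K$ of modulus $\ell$, and put
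$$\cD(\ell,p)=\Big\{\Delta>1\text{ fundamental discriminant}:\ \leg{\Delta}{\ell}=1,\ p\nmid h^-_\ell(\Delta)\Big\}.$$
They prove that $\cD(\ell,p)$ has $\gg\sqrt X/\log X$ elements up to $X$ provided it is not empty, and they verify this hypothesis when $\ell=2p+1$. Our purpose is to go past the exponent $\frac12$.

For a set $\cD$ of positive integers, $\cD(X)$ denotes the number of its elements up to $X$. The lower logarithmic density of $W\subset[1,\infty)$ is $\liminf_{X\to\infty}\frac1{\log X}\int_{W\cap[1,X]}\frac{dt}t$.

\begin{Theorem}\label{main}
Let $p\geq5$ and $\ell\equiv 1\pmod p$ be primes, and let $\cD=\cD(\ell,p)$.
\begin{enumerate}[label=(\roman*)]
\item For every $\varepsilon>0$ and all sufficiently large $X$,
$$\sum_{\Delta\in\cD,\ \Delta\leq X}\frac1{\sqrt\Delta}\ \geq\ X^{1/4-\varepsilon}.$$
\item Let $\frac12<\beta<\frac34$. The set of $X$ for which $\cD(X)\geq X^\beta$ has lower logarithmic density at least $\frac1\beta-1$. In particular
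$$\limsup_{X\to\infty}\frac{\log\cD(X)}{\log X}\geq\frac34 .$$
\item For all sufficiently large $X$, we have $\cD(X)\gg\sqrt X/\log X$.
\end{enumerate}
\end{Theorem}

Part (iii) is the bound of \cite{LM} without its hypothesis. For the sum in (i), that bound gives only $\gg\log\log X$. The density in (ii) is always larger than $\frac13$, and it tends to $1$ as $\beta\to\frac12$.

One can also impose local conditions. Let $\Sigma^+$ and $\Sigma^-$ be disjoint finite sets of primes not dividing $2\ell$. Let $\cD(\ell,p,\Sigma^+,\Sigma^-)$ be the set of $\Delta\in\cD(\ell,p)$ such that the primes of $\Sigma^+$ split and those of $\Sigma^-$ are inert in $\Q(\sqrt\Delta)$. Borrowing a word of Mazur \cite{Mazur}, call a prime $s\nmid 2p\ell$ \emph{good} if $s\not\equiv1\pmod p$ and $s$ is not a $p$th power modulo $\ell$.

\begin{Theorem}\label{local}
The conclusions of Theorem \ref{main} hold for $\cD=\cD(\ell,p,\Sigma^+,\Sigma^-)$ whenever this set is non-empty. It is non-empty if $\Sigma^-$ is empty or consists of one good prime.
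\end{Theorem}

The set $\cD(\ell,p,Q)$ of \cite[Theorem 1]{LM} is cut out of $\cD(\ell,p)$ by the condition $\leg\Delta Q=-1$, for $Q$ squarefree and prime to $2p\ell$. It is a finite union of the sets above. So (i)--(iii) hold for it under the non-emptiness hypothesis of \cite{LM}, without their restriction $Q\not\equiv\pm1\pmod p$, and they hold unconditionally if $Q$ has a good prime factor. The application to elliptic curves in \cite{LM} improves in the same way.

\begin{Corollary}\label{bsd}
Let $E=X_0(11)$. Let $\cD$ be the set of fundamental discriminants $\Delta>1$ with $\leg\Delta5=-1$ and $\leg\Delta{11}=1$ such that the twist $E^{(\Delta)}/\Q$ has trivial $5$-Selmer group and satisfies the $5$-part of the BSD conjecture. Then the conclusions of Theorem \ref{main} hold for $\cD$.
\end{Corollary}

These results rest on a statement about arbitrary modular forms of half-integral weight.

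\begin{Theorem}\label{general}
Let $p$ be an odd prime and $\fp$ a place of $\overline\Q$ above $p$. Let $g=\sum_{n\geq0}a(n)q^n$ be a holomorphic modular form of weight $\lambda+\frac12$ on $\Gamma_0(N)$, $4\mid N$, with character $\psi$, whose coefficients are $\fp$-integral elements of a number field. Put
$$\cA=\{n\geq1:\ a(n)\not\equiv0\ (\mathrm{mod}\ \fp)\}.$$
If $\cA$ meets infinitely many classes of $\Q^\times/\Q^{\times2}$, then $\cA(X)\geq X^{3/4-\varepsilon}$ for every $\varepsilon>0$ and all sufficiently large $X$.
\end{Theorem}

The hypothesis is necessary, since $\cA(X)\ll\sqrt X$ without it. For comparison, Bella\"iche, Green and Soundararajan \cite{BGS} prove $\cA(X)\gg\sqrt X/\log\log X$ in a setting that includes theta series. Recently Wang \cite{Wang} reached the exponent $\frac34$ for the parity of the partition function. His proof uses the pole of the generating function and a congruence modulo $2$ with a modular function, and neither is available here.

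\begin{remark}
We do not prove that $\cD(\ell,p)$ has positive density, as is conjectured in \cite{LM}. Nor do we prove that $\cD(X)\geq X^\beta$ for \emph{all} large $X$ with some $\beta>\frac12$. Theorem \ref{general} does hold for all large $X$, but a discriminant $\Delta$ may account for $\sqrt{X/\Delta}$ non-zero coefficients. So we cannot exclude that, for some $X$, nearly all the coefficients we find come from discriminants of size about $\sqrt X$.
\end{remark}

The proof has three steps.

The first (\S\S\ref{s:arith}--\ref{s:eis}) constructs a form of weight $\frac32$ whose coefficients modulo $p$ detect $\cD(\ell,p)$. The idea that such a form comes from an Eisenstein congruence with a unary theta series is that of \cite{LM}, where the Baruch--Mao correspondence is used. We take instead the Shintani lift of an integral cohomology class. This also gives the coefficients of square index, from which non-emptiness follows.

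The second step (\S\S\ref{s:half}--\ref{s:match}) is the main one. We arrange the coefficients $a(m_1m_2\nu)$ in a matrix of power series, according to the classes of $\nu$ modulo $m_1$ and modulo $m_2$. If few of them are non-zero, then a further sorting modulo an auxiliary prime makes a large minor non-zero. This minor is a modular form, and Sturm's bound applied to it gives many non-zero coefficients at once. Reading the rank from leading terms by duality for the assignment problem is Murota's combinatorial relaxation \cite{Murota}, and the breaking of ties at random is in the spirit of \cite{MVV}.

The third step (\S\ref{s:general}) is an induction which enlarges $m_1$ and $m_2$ by one small prime at a time, until both have size $X^{1/4}$. The non-zero coefficients found at one stage reappear when the forms of the next stage are expanded at another cusp. The use of other cusps to prove non-vanishing modulo $p$ goes back to Bruinier \cite{Bruinier} and Radu \cite{Radu}.

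\section*{Notation}

We fix a place $\fp$ of $\overline\Q\subset\C$ above $p$, with residue field $\F=\overline\F_p$, and a surjective homomorphism $\log_{\ell,p}:(\Z/\ell\Z)^\times\to\Z/p\Z$. For the real quadratic field of discriminant $\Delta$, we write $h(\Delta)$ for the class number and $\epsilon_\Delta>1$ for the fundamental unit. If $\fl$ is a split prime above $\ell$, then $\log_{\fl,p}$ is reduction modulo $\fl$ followed by $\log_{\ell,p}$. The letters $r,s,s'$ denote primes, $q=e^{2\pi iz}$, and the entries of a matrix $\gamma$ are written $\mat{a_\gamma}{b_\gamma}{c_\gamma}{d_\gamma}$.

\section{Arithmetic background}\label{s:arith}

\subsection{The minus part of the ray class group}

The following criterion is proved in \cite[\S1]{LM}. We include a short argument.

\begin{lem}\label{criterion}
Suppose that $\ell$ splits in $K=\Q(\sqrt\Delta)$, and let $\fl\mid\ell$. Then $p\nmid h^-_\ell(\Delta)$ if and only if $h(\Delta)\log_{\fl,p}(\epsilon_\Delta)\neq0$ in $\Z/p\Z$.
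\end{lem}

\begin{proof}
Tensor the exact sequence $\cO_K^\times\to(\cO_K/\ell)^\times\to\Cl_{K,\ell}\to\Cl_K\to1$ with $\Z_p$ and take minus parts. The groups $\cO_K^\times\otimes\Z_p$ and $\Cl_K\otimes\Z_p$ are equal to their minus parts. The minus part of $(\cO_K/\ell)^\times\otimes\Z_p$ projects isomorphically onto the cyclic group $(\cO_K/\fl)^\times\otimes\Z_p$, which $\epsilon_\Delta$ generates exactly when $\log_{\fl,p}(\epsilon_\Delta)\neq0$.
\end{proof}

\subsection{Geodesic cycles on $X_0(\ell)$}

The homomorphism $\gamma\mapsto\log_{\ell,p}(d_\gamma)$ on $\Gamma_0(\ell)$ kills the elements of finite order, because $p\geq5$. It kills the parabolic elements, because these have $d_\gamma\equiv\pm1\pmod\ell$. It therefore factors through the free abelian group $H_1(X_0(\ell),\Z)$, and lifts to a homomorphism from this group to $\Z$. Let $\omega$ be the harmonic $1$-form on $X_0(\ell)$ representing such a lift. For any point or cusp $z_0$ and any $\gamma\in\Gamma_0(\ell)$,
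\begin{equation}\label{periods}
\int_{z_0}^{\gamma z_0}\omega\in\Z,\qquad\int_{z_0}^{\gamma z_0}\omega\equiv\log_{\ell,p}(d_\gamma)\pmod p .
\end{equation}

For $D>0$ and $\alpha\in\Z/2\ell\Z$, let $\cQ_{D,\alpha}$ be the set of integral binary quadratic forms $\Phi=[A,B,C]$ of discriminant $D$ with $\ell\mid A$ and $B\equiv\alpha\pmod{2\ell}$. It is stable under $\Gamma_0(\ell)$, and empty unless $D\equiv\alpha^2\pmod{4\ell}$. Attach to $\Phi$ the geodesic from $\frac{-B-\sqrt D}{2A}$ to $\frac{-B+\sqrt D}{2A}$. For $A=0$ we take the limit, so that it runs from $\infty$ to $-C/B$ if $B>0$. Let $C_\Phi$ be its quotient by the stabilizer of $\Phi$ in $\Gamma_0(\ell)$, and put
$$I(D,\alpha)=\sum_{\Phi\in\cQ_{D,\alpha}/\Gamma_0(\ell)}\int_{C_\Phi}\omega .$$
Changing $\Phi$ to $-\Phi$ shows that $I(D,-\alpha)=-I(D,\alpha)$.

\begin{lem}\label{cycles}
\begin{enumerate}[label=(\roman*)]
\item Let $D=\Delta f^2\equiv\alpha^2\pmod{4\ell}$, with $\Delta>1$ fundamental and $\ell\nmid D$. Let $\fl$ be the prime above $\ell$ containing $\sqrt D-\alpha$. Then $I(D,\alpha)$ is an integer, and
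$$I(D,\alpha)\equiv2h(\Delta)\log_{\fl,p}(\epsilon_\Delta)\sum_{e\mid f}e\prod_{r\mid e}\Big(1-\leg\Delta r\frac1r\Big)\pmod p .$$
\item Let $n\geq1$ be prime to $\ell$. Then $I(n^2,n)-n\int_\infty^0\omega$ is an integer, congruent to $\sum_{e\mid n}\varphi(e)\log_{\ell,p}(e)$ modulo $p$, where $\varphi$ is Euler's function.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D\equiv\alpha^2\pmod{4\ell}$ be prime to $\ell$. A form of discriminant $D$ has exactly two isotropic lines modulo $\ell$. Moving one or the other to the first basis vector by an element of $\SL_2(\Z)$ gives middle coefficients $\alpha$ and $-\alpha$ modulo $2\ell$. Hence $\cQ_{D,\alpha}/\Gamma_0(\ell)$ is in bijection with the set of $\SL_2(\Z)$-classes of forms of discriminant $D$ (see \cite[\S I.1]{GKZ}).

(i) Write $\Phi=\frac fe[A,B,C]$, with $e\mid f$ and $[A,B,C]$ primitive of discriminant $\Delta e^2$. Let $\upsilon_e=\frac{t+ue\sqrt\Delta}2>1$ generate the totally positive units of the order of conductor $e$. The cycle $C_\Phi$ goes from a point $z_0$ to $\gamma z_0$, where
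$$\gamma=\begin{pmatrix}(t-Bu)/2&-Cu\\ Au&(t+Bu)/2\end{pmatrix}\in\Gamma_0(\ell).$$
Since $B\equiv e\sqrt\Delta\pmod\fl$, we have $d_\gamma\equiv\upsilon_e\pmod\fl$. By \eqref{periods}, the classes with a given $e$ contribute $h^+_e\log_{\fl,p}(\upsilon_e)$, where $h_e^+$ is the narrow class number of the order. The class number formula for orders says that $\upsilon_e^{h_e^+}$ is $\epsilon_\Delta^{2h(\Delta)}$ raised to the power $e\prod_{r\mid e}(1-\leg\Delta r\frac1r)$.

(ii) The classes are represented by $[0,n,C]$ with $0\leq C<n$. The path from $\infty$ to $-C/n$ is the sum of the paths from $\infty$ to $0$ and from $0$ to $-C/n$. Moreover $-C/n=\gamma0$ for some $\gamma\in\Gamma_0(\ell)$ with $d_\gamma=n/\gcd(C,n)$. Now apply \eqref{periods}.
\end{proof}

\section{An Eisenstein congruence in weight $\frac32$}\label{s:eis}

We use Shintani's theorem \cite{Shintani} in its vector-valued form (see \cite[\S\S5--6]{AS}). For $F\in S_2(\Gamma_0(\ell))$, it says that the series
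$$\sum_{D>0}\ \sum_{\Phi\in\cQ_{D,\alpha}/\Gamma_0(\ell)}\Big(\int_{C_\Phi}F(z)\,dz\Big)q^{D/4\ell}\qquad(\alpha\in\Z/2\ell\Z)$$
are the components of a cusp form of weight $\frac32$ for the Weil representation of $(\Z/2\ell\Z,\ \alpha^2/4\ell)$. In other words, they transform under the metaplectic cover of $\SL_2(\Z)$ in the same way as the series $\theta_\alpha=\sum_{n\equiv\alpha\,(2\ell)}nq^{n^2/4\ell}$.

Fix an odd Dirichlet character $\chi$ modulo $\ell$.

\begin{prop}\label{form}
There is a cusp form $g=\sum a(n)q^n$ of weight $\frac32$ on $\Gamma_0(4\ell^2)$, with character $\chi\cdot\leg{-4}{\cdot}$ and coefficients in $\Z[\chi]$, such that the following hold modulo $\fp$.
\begin{enumerate}[label=(\roman*)]
\item If $n$ is not a square and $a(n)\not\equiv0$, then $n=\Delta f^2$ with $\Delta\in\cD(\ell,p)$ and $f\in\Z$.
\item If $\Delta\in\cD(\ell,p)$, then $a(\Delta)\not\equiv0$, and $a(\Delta s^2)\equiv\chi(s)\big(s+1-\leg\Delta s\big)a(\Delta)$ for every prime $s\neq\ell$.
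\item We have $a(1)\equiv0$, and $a(s^2)\equiv\chi(s)(s-1)\log_{\ell,p}(s)$ for every prime $s\neq\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\omega=F_1\,dz+\iota^*(F_2\,dz)$, with $F_1,F_2\in S_2(\Gamma_0(\ell))$ and $\iota(z)=-\bar z$. The involution $\iota$ carries the oriented cycle of $[A,B,C]$ to that of $[-A,B,-C]$. So $I(D,\alpha)$ does not change if we replace $\omega$ by $(F_1+F_2)\,dz$, and Shintani's theorem applies to the series $S_\alpha=\sum_DI(D,\alpha)q^{D/4\ell}$.

Both $\theta_\alpha$ and $S_\alpha$ are odd in $\alpha$, and $\theta_1,\dots,\theta_{\ell-1}$ are linearly independent. Thus $\theta_\alpha\mapsto S_\alpha$ defines a linear map commuting with the metaplectic group. By \cite[\S2]{Shimura},
$$\theta_\chi(z)=\frac12\sum_\alpha\chi(\alpha)\theta_\alpha(4\ell z)=\sum_{n\geq1}\chi(n)nq^{n^2}$$
is a cusp form on $\Gamma_0(4\ell^2)$ with character $\chi\cdot\leg{-4}\cdot$. The substitution $z\mapsto4\ell z$ conjugates $\Gamma_0(4\ell^2)$ into $\SL_2(\Z)$, so the same is true of
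$$g=\frac12\sum_\alpha\chi(\alpha)S_\alpha(4\ell z)-\Big(\int_\infty^0\omega\Big)\theta_\chi .$$
In the first term, the coefficient of $q^D$ is $\chi(\alpha)I(D,\alpha)$ if $D\equiv\alpha^2\pmod{4\ell}$ for some $\alpha$ prime to $\ell$, and it is zero otherwise. The assertions now follow from Lemmas \ref{criterion} and \ref{cycles}.
\end{proof}

\section{Half-integral weight modular forms modulo $p$}\label{s:half}

\subsection*{Notation}
In \S\S\ref{s:half}--\ref{s:general}, $p$ is any odd prime, and $g$, $N$, $\psi$, $\cA$ are as in Theorem \ref{general}. The hypothesis on square classes is made only where stated. We put $w=\lambda+\frac12$ and $\Gamma=\Gamma_1(N)$. A form and its reduction modulo $\fp$ are denoted by the same letter, and coefficients are read in $\F$. Implied constants may depend on $g$, $N$ and $\fp$.

\subsection{The action of $\SL_2(\Z/M\Z)$}

Let $\theta=\sum_{n\in\Z}q^{n^2}$ and $j(\gamma,z)=\theta(\gamma z)/\theta(z)$. In weight $v\in\frac12\Z$, the group $\Gamma$ acts on the right by $f|\gamma=j(\gamma,z)^{-2v}f(\gamma z)$. For $M$ prime to $pN$, put $G_M=\SL_2(\Z/M\Z)=\Gamma/(\Gamma\cap\Gamma(M))$, and let $B_M$ be the subgroup of \emph{lower} triangular matrices. If $M$ and $M'$ are coprime, we identify $G_{MM'}$ with $G_M\times G_{M'}$.

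Let $\cM_v(M)\subset\F[[q^{1/M}]]$ be the space of reductions of the holomorphic forms of weight $v$ on $\Gamma\cap\Gamma(M)$ whose coefficients are $\fp$-integral elements of a number field. By Deligne and Rapoport \cite[VII, Corollaire 3.12]{DR}, if $f$ has integral weight on $\Gamma(M')$, if $p^a\,\|\,M'$ and if $\gamma\in\Gamma_0(p^a)$, then the least $\fp$-adic valuation of a Fourier coefficient is the same for $f$ and for $f|\gamma$. After multiplication by $\theta$, this applies to our forms and to all $\gamma\in\Gamma$. Hence $G_M$ acts on $\cM_v(M)$, compatibly with products. We write $\ord f$ for the least exponent of $q$ occurring in $f$.

\begin{lem}\label{valence}
Put $C_0=[\SL_2(\Z):\Gamma]/12$. For every non-zero $f\in\cM_v(M)$,
$$\frac1{|G_M|}\sum_{\gamma\in G_M}\ord(f|\gamma)\leq C_0v .$$
\end{lem}

\begin{proof}
The series $\prod_\gamma(f|\gamma)^4$ is non-zero, and it is the reduction of a form of weight $4v|G_M|$ on $\Gamma$. By Sturm's theorem \cite{Sturm}, its order is at most $C_0$ times its weight.
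\end{proof}

We shall often rescale the variable. Let $t\geq1$ be odd, let $\gamma\in\Gamma$ with $t\mid b_\gamma$, and put $\gamma^{(t)}=\mat{a_\gamma}{b_\gamma/t}{tc_\gamma}{d_\gamma}$. On $\Gamma$ we have $j(\gamma,z)=\leg{c_\gamma}{d_\gamma}(c_\gamma z+d_\gamma)^{1/2}$ and $d_\gamma\equiv1\pmod4$. By quadratic reciprocity, in weight $w$ we get
\begin{equation}\label{rescale}
f(z/t)\,|\,\gamma=\leg{d_\gamma}t\,(f|\gamma^{(t)})(z/t).
\end{equation}

Let $M$ be squarefree and $s\mid M$. In $G_s$, put $\tau_s=\mat1101$ and $\sigma_s=\mat0{-1}10$. The elements $\tau_s^i$, for $i$ modulo $s$, together with $\sigma_s$, represent $B_s\backslash G_s$. We write $\Tr_s=\sigma_s+\sum_i\tau_s^i$. The element $\tau_s$ multiplies $q^{\nu/M}$ by $\xi^\nu$, for a primitive $s$th root of unity $\xi$. Therefore $\Pi_{s,b}=\frac1s\sum_i\xi^{-bi}\tau_s^i$ extracts the terms $q^{\nu/M}$ with $\nu\equiv b\pmod s$.

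\subsection{Coefficients at the multiples of an integer}

Let $U(m)$ send $\sum a(n)q^n$ to $\sum a(mn)q^n$. For $s\nmid pN$, the $n$th coefficient of $g|T(s^2)$ is, by \cite[Theorem 1.7]{Shimura},
\begin{equation}\label{hecke}
a(s^2n)+\psi(s)\leg{(-1)^\lambda n}ss^{\lambda-1}a(n)+\psi(s)^2s^{2\lambda-1}a(n/s^2).
\end{equation}
We use this formula to define $T(s^2)$ on all power series, and we put
$$R_s=s\,T(s^2)-(s+1)\,U(s^2).$$
These operators commute for different $s$. For $m$ squarefree and prime to $pN$, put
$$u_m=u_m(g)=\sum_{\nu\geq0}a(m\nu)q^{\nu/m}.$$

\begin{lem}\label{trace}
The series $u_m$ lies in $\cM_w(m)$ and is fixed by $B_m$. For $s\nmid pNm$,
$$u_{ms}(g)|\Tr_s=s\,u_m(g|T(s^2)),\qquad u_{ms}(g)|\Pi_{s,0}=u_m(g|U(s^2)).$$
\end{lem}

\begin{proof}
We argue in characteristic zero. By \cite[Proposition 1.5]{Shimura}, $g_m=g|U(m)$ is a form on $\Gamma_0(Nm)$ with character $\psi\cdot\leg{4m}\cdot$. As $u_m=g_m(z/m)$, the first assertion follows from \eqref{rescale}, the two quadratic symbols cancelling. The last formula is immediate.

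By its definition as a double coset operator, $g|T(s^2)$ is $s^{-2}$ times the trace of $g(z/s^2)$ from $\Gamma\cap\Gamma^0(s^2)$ to $\Gamma$. The trace to the intermediate group $\Gamma\cap\Gamma^0(s)$ is $\sum_{i\bmod s}g\big((z+si)/s^2\big)=s\,u_s$. This proves the remaining formula for $m=1$.

In general, apply this case to $g_m$, of level $Nm$, and replace $z$ by $z/m$. Representatives $\gamma\in\Gamma\cap\Gamma(m)$ of $B_s\backslash G_s$ give representatives $\gamma^{(m)}\in\Gamma_1(Nm)$, and for them the sign in \eqref{rescale} is $1$. Finally $g_m|T(s^2)=g|T(s^2)|U(m)$, by \eqref{hecke} with the character of $g_m$.
\end{proof}

The next proposition describes an arithmetic progression of $u_{md}$ at another cusp. Part (ii) says that the coefficients of $u_m$ can be recognized there, and part (iii) that the whole expansion is about as sparse as $g$.

\begin{prop}\label{cusp}
Let $md$ be squarefree and prime to $pN$, and let $b\in\Z$. Put
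$$u_{m,d,b}=\sum_{\nu\equiv b\ (d)}a(md\nu)q^{\nu/md},\qquad f=u_{m,d,b}\,\Big|\prod_{s\mid d}\sigma_s=\sum_{\nu\geq0}c(\nu)q^{\nu/md}.$$
\begin{enumerate}[label=(\roman*)]
\item The series $f$ lies in $\cM_w(md)$ and is fixed by $B_m$.
\item The $m\nu$th coefficient of $g|\prod_{s\mid d}R_s$ is $d\cdot c(d\nu)$.
\item If $\nu>0$ and $c(\nu)\neq0$, then $md\nu=e^2n$ with $e\mid d^2$, $n\in\cA$ and $m\mid n$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $f=u_{md}|\prod_{s\mid d}\Pi_{s,b}\sigma_s$. As $G_d$ commutes with $G_m$, this gives (i).

Let $u$ be any element fixed by $B_s$. Then $u|\sigma_s=u|\Tr_s-s\,u|\Pi_{s,0}$, which is fixed by $\tau_s$. For $i\neq0$, the coset $B_s\tau_s^i\sigma_s$ is $B_s\tau_s^{-1/i}$, so $u|\tau_s^i\sigma_s\Pi_{s,0}=u|\Pi_{s,0}$. When $s\nmid b$ we have $\sum_{i\neq0}\xi^{-bi}=-1$, and hence
$$u|\Pi_{s,b}\,\sigma_s\,\Pi_{s,0}=\frac1s\,u\big|\big(\Tr_s-(s+1)\Pi_{s,0}\big).$$
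Use this for every $s\mid d$, expand the product, and apply the traces first in each term. By Lemma \ref{trace}, we get $f|\prod_s\Pi_{s,0}=d^{-1}u_m(g|\prod_sR_s)$. This is (ii), in which, as in all that follows, $b$ is understood to be prime to $d$.

For $u$ as above, the span of the $G_s$-translates of $u$ is spanned by $u|\Tr_s$ and the $u|\tau_s^i$. So $f$ is a linear combination of unipotent translates of the series $u_{md/d_1}(g_1)$, where $d_1\mid d$ and $g_1=g|\prod_{s\mid d_1}T(s^2)$. If $q^{\nu/md}$ occurs in this series, then $md\nu=d_1^2n_1$, where $q^{n_1}$ occurs in $g_1$. By \eqref{hecke}, $d_1^2n_1=e^2n$ with $e\mid d_1^2$ and $n\in\cA$. Since $m$ is prime to $d$, it divides $n$. This proves (iii).
\end{proof}

\subsection{Two consequences with one auxiliary prime}

The first is a variant of results of Bruinier \cite{Bruinier}.

\begin{lem}\label{oneprime}
Let $s\nmid pN$, and suppose that $g|R_s\neq0$. Then $\cA$ contains an integer exactly divisible by $s$, and an integer $n$ with $\leg ns=-1$.
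\end{lem}

\begin{proof}
Proposition \ref{cusp}(ii) shows that $u_{1,s,1}\neq0$, which is the first assertion.

Suppose that the second fails, and put $\kappa=\psi(s)\leg{-1}s^\lambda s^\lambda$. By Lemma \ref{trace}, $u_s|\sigma_s=s\,g|(T(s^2)-U(s^2))$. By \eqref{hecke}, $f=u_s|\sigma_s-\kappa g$ is then a power series in $q^s$. It is the reduction of a form on $\Gamma\cap\Gamma_0(s)$. By \eqref{rescale}, $f(z/s)$ lies in $\cM_w(s)$, and $B_s$ acts on it through $\gamma\mapsto\leg{d_\gamma}s$. Its exponents are integers, so it is also fixed by $\tau_s$. The upper and lower unipotent matrices generate $G_s$, so $f(z/s)$ is fixed by $G_s$. As some element of $B_s$ acts by $-1$, we get $f=0$. Then $u_s=\kappa g$ has integral exponents, contrary to the first assertion.
\end{proof}

The second is the argument of Kohnen and Ono \cite{KO}, in our notation.

\begin{lem}\label{KO}
If $\cA$ meets infinitely many square classes, then $\cA\cap[1,X]$ meets $\gg\sqrt X/\log X$ of them for large $X$.
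\end{lem}

\begin{proof}
Put $C=2C_0w$. Choose $n_0\in\cA$ which is not a square in the field generated by $\zeta_{pN}$ and the $\sqrt n$ with $1\leq n\leq C$. The primes $s>\max(C,n_0)$ with
$$s\equiv1\ (\mathrm{mod}\ pN),\qquad\leg{n_0}s=-1,\qquad\leg ns=1\quad(1\leq n\leq C)$$
have positive density. For such an $s$, put $f=u_s-g|T(s^2)+g$. By \eqref{hecke}, its constant term is zero, and its coefficient of $q^n$ is $(1-\leg ns)a(n)$ for integers $1\leq n<s$. So $f\neq0$, and no integer $n\leq C$ is an exponent of $f$. As $f$ is fixed by $B_s$, a proportion at least $s/(s+1)$ of the $f|\gamma$ have the same order as $f$. Lemma \ref{valence} gives $\ord f\leq C$. Hence $\cA$ contains an integer $n\leq Cs^2$ exactly divisible by $s$. Now let $s$ run between $\frac12\sqrt{X/C}$ and $\sqrt{X/C}$. A squarefree integer up to $X$ has at most two prime factors in this range.
\end{proof}

\section{Matchings of Fourier coefficients}\label{s:match}

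\subsection*{Notation}
In this section $X\geq3$ and $\cL=\log X$. The positive integers $m_1,m_2,d$ have a product which is squarefree, prime to $pN$ and at most $X$. We put $m=m_1m_2$. The implied constants do not depend on $m_1,m_2,d$. For a series $f=\sum_{\nu\geq0}c(\nu)q^{\nu/md}$, we put $\supp f=\{\nu:c(\nu)\neq0\}$.

\begin{defn}
An \emph{$(m_1,m_2)$-matching} is a set of non-negative integers prime to $m$ which are pairwise incongruent modulo $m_1$ and pairwise incongruent modulo $m_2$.
\end{defn}

Both results of this section concern a series $f$ satisfying the following condition, where $\rho\geq1$ and $1\leq Y\leq X$ are integers:
\begin{equation}\label{H}
\begin{gathered}
\supp f\cap[0,Y]\text{ contains an $(m_1,m_2)$-matching with $\rho$ elements,}\\
\text{and }\supp f\cap[0,2Y]\text{ has at most $Z$ elements.}
\end{gathered}
\end{equation}

\subsection{From a matching to a non-zero minor}

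No modularity is used here.

\begin{lem}\label{minor}
Assume \eqref{H}. There are a prime $r\nmid pNmd$, with $r\ll Z\cL^3/\rho$, and a class $e$ modulo $r$, such that the matrix
$$\mathbf M=\Bigg(\sum_{\substack{\nu\equiv b_1\,(m_1),\ \nu\equiv b_2\,(m_2)\\ \nu\equiv e\,(r)}}c(\nu)t^\nu\Bigg)_{b_1\in\Z/m_1\Z,\ b_2\in\Z/m_2\Z}$$
has rank $\gg\rho/\cL^3$ over $\F((t))$.
\end{lem}

\begin{proof}
\emph{Leading terms.} Keep only the $\rho$ rows and the $\rho$ columns met by the matching. For a row $i$ and a column $j$, let $\nu_{ij}$ be the least element of $\supp f$ in the corresponding class modulo $m$, or $\infty$ if there is none. The finite $\nu_{ij}$ are distinct. Put $\nu'_{ij}=\min(\nu_{ij},2Y)$, and number the rows and columns from $1$ to $\rho$ so that $\sum_i\nu'_{ii}$ is as small as possible. By Egerv\'ary's duality theorem for the assignment problem \cite[Chapter 17]{Schrijver}, there are integers $\mu_i,\mu'_j$ with
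$$\mu_i+\mu'_j\leq\nu'_{ij}\quad\text{for all }i,j,\qquad\mu_i+\mu'_i=\nu'_{ii}\quad\text{for all }i .$$
Call $(i,j)$ \emph{tight} if $\mu_i+\mu'_j=\nu_{ij}$. A tight pair has $\nu_{ij}\leq2Y$, so there are at most $Z$ tight pairs. The given matching shows that $\sum_i\nu'_{ii}\leq\rho Y$. Thus the set $I$ of indices $i$ with $\nu_{ii}<2Y$ has at least $\rho/2$ elements, and $(i,i)$ is tight for $i\in I$.

\emph{Control of the degrees.} Put $J=\lceil\log_2\rho\rceil$ and $I_J=I$. For $h=J,\dots,0$, let $I_{h-1}$ be the set of $i\in I_h$ such that row $i$ and column $i$ each contain at most $2^{h-1}$ tight pairs of $I_h\times I_h$. Then $I_{-1}$ is empty, so $|I_h\smallsetminus I_{h-1}|\geq\rho/(2J+2)$ for some $h$. Let $D=2^h$, and let $W$ be the set of tight pairs in $I_h\times I_h$. Every row and every column contains at most $D$ elements of $W$. For $i\in I_h\smallsetminus I_{h-1}$, either row $i$ or column $i$ contains more than $D/2$ of them. Therefore
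\begin{equation}\label{edges}
Z\geq|W|\gg D\rho/\cL .
\end{equation}

\emph{Choice of $r$ and $e$.} Consider the first $\lceil4D\log_2(2X)\rceil$ primes not dividing $pNmd$. They are $\ll D\cL^2$, hence $\ll Z\cL^3/\rho$ by \eqref{edges}. Say that $(i,j)\in W$ is \emph{isolated} by $r$ if $\nu_{ij}\not\equiv\nu_{i'j'}\pmod r$ for all the other $(i',j')\in W$ in the same row or the same column. There are fewer than $2D$ such $(i',j')$, and each difference $\nu_{ij}-\nu_{i'j'}$ has at most $\log_2(2X)$ prime factors. So every element of $W$ is isolated by at least half of our primes, and one of these primes $r$ isolates at least half of $W$. For some class $e$ modulo $r$, the number of isolated pairs with $\nu_{ij}\equiv e$ is then at least
$$\frac{|W|}{2r}\gg\frac\rho{\cL^3}.$$

Multiply row $i$ of $\mathbf M$ by $t^{-\mu_i}$ and column $j$ by $t^{-\mu'_j}$. The submatrix indexed by $I_h\times I_h$ now has entries in $\F[[t]]$. The entry $(i,j)$ has a non-zero constant term exactly when $(i,j)\in W$ and $\nu_{ij}\equiv e\pmod r$. In the matrix of constant terms, each isolated pair just counted is the only non-zero entry of its row and of its column. The bound on the rank follows.
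\end{proof}

\subsection{Transfer of a matching to another cusp}

For squarefree $n$, put $\cE(n)=\prod_{s\mid n}(s+1)-\prod_{s\mid n}(s-1)$, so that $\cE(1)=0$. In the following proposition, the size of the new indices is governed by the number $Z$ of non-zero coefficients, and not by $Y$.

\begin{prop}\label{transfer}
There is a constant $c_0>0$ with the following property. Let $f\in\cM_w(md)$ be fixed by $B_m$ and satisfy \eqref{H}. Then for every $\delta\in G_d$, the set $\supp(f|\delta)$ contains an $(m_1,m_2)$-matching $\cN$ such that
$$|\cN|\geq\frac{c_0\rho}{\cL^3}-\cE(m_1)-\cE(m_2),\qquad\nu\ll\frac{md^4Z\cL^3}\rho\quad\text{for all }\nu\in\cN .$$
\end{prop}

\begin{proof}
Take $r$, $e$ and $\mathbf M$ from Lemma \ref{minor}, and let $\rho'\gg\rho/\cL^3$ be the rank of $\mathbf M$. Note that $r\geq3$. Put $F=f(z/r)$. By \eqref{rescale}, $F$ lies in $\cM_w(mdr)$, it is fixed by $B_m$, and $B_r$ acts on it by signs. By the same formula, $(f|\delta)(z/r)=F|\delta'$ for some $\delta'\in G_d$.

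\emph{A matrix of modular forms.} Let $x_1,x_2,x_3$ run through systems of representatives of $B_{m_1}\backslash G_{m_1}$, $B_{m_2}\backslash G_{m_2}$ and $B_r\backslash G_r$ which contain all the upper unipotent matrices. Take an indeterminate $y_{x_3}$ for each $x_3$, and write $y_\infty$ for the one attached to the only non-unipotent $x_3$. Put
$$\mathbf F(y)=\Big(\sum_{x_3}y_{x_3}\,F|x_1x_2x_3\Big)_{x_1,x_2},$$
and define $\mathbf F'(y)$ in the same way, with $F|\delta'$ in place of $F$.

When $x_1,x_2,x_3$ are unipotent, their product multiplies $q^{\nu/mdr}$ by $(\xi_1\xi_2\xi_3)^\nu$. Here $x_i\mapsto\xi_i$ is a bijection onto the roots of unity of order dividing $m_1$, $m_2$ and $r$ respectively. Apply Fourier inversion to the rows with $x_1$ unipotent and to the columns with $x_2$ unipotent, and leave the other rows and columns in place. These operations are invertible over $\F$. The new rows and columns are indexed by $b_1\in\Z/m_1\Z$ and $b_2\in\Z/m_2\Z$, and the entry $(b_1,b_2)$ is
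\begin{equation}\label{entry}
\sum_{x_3\text{ unipotent}}y_{x_3}\sum_{\nu\equiv b_1\,(m_1),\ \nu\equiv b_2\,(m_2)}c(\nu)\,\xi_3^\nu\,q^{\nu/mdr}\ +\ y_\infty\cdot(\text{a power series}).
\end{equation}
The same holds for $\mathbf F'(y)$, with the coefficients of $f|\delta$ in place of the $c(\nu)$.

Setting $y_\infty=0$ and $y_{x_3}=\xi_3^{-e}/r$ in \eqref{entry} gives the matrix $\mathbf M$, with $t=q^{1/mdr}$. Hence $\mathbf F(y)$ has a non-zero minor of size $\rho'$. It is a homogeneous polynomial of degree $\rho'$ in $y$. Let $P\neq0$ be the coefficient of one of its monomials. Then $P\in\cM_{w\rho'}(mdr)$.

\emph{A conjugate of small order.} Let $\gamma=\gamma_1\gamma_2\gamma_3\delta'$, with $\gamma_1\in G_{m_1}$, $\gamma_2\in G_{m_2}$ and $\gamma_3\in G_r$. The matrix $\mathbf F(y)|\gamma$ is obtained from $\mathbf F'(y)$ by permuting the rows, permuting the columns, and permuting the variables up to sign according to the action of $\gamma_3$ on $B_r\backslash G_r$. So $P|\gamma$ is, up to sign, the coefficient of a monomial in a minor of $\mathbf F'(y)$ of size $\rho'$.

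As $G_r$ is transitive on $B_r\backslash G_r$, the degree of this monomial in $y_\infty$ has mean $\rho'/(r+1)\leq\rho'/4$ over $\gamma_3$. It is thus at most $\rho'/2$ for at least half of the $\gamma_3$. The corresponding elements $\gamma$ make up a proportion at least $1/(2|G_d|)\geq1/(2d^3)$ of $G_{mdr}$. All orders are non-negative, so by Lemma \ref{valence} one of these $\gamma$ satisfies
$$\ord(P|\gamma)\leq2C_0wd^3\rho' .$$

\emph{The new matching.} By the Cauchy--Binet formula, $P|\gamma$ is an $\F$-linear combination of the coefficients of the same monomial in the minors of the Fourier transformed matrix $\mathbf F'(y)$. Expand these minors. We find $\rho'$ entries, in distinct rows and distinct columns, and in each of them the coefficient of one variable, such that the orders of these $\rho'$ coefficients add up to at most $2C_0wd^3\rho'$. Moreover the variable is $y_\infty$ for at most $\rho'/2$ of them.

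Discard those for which the variable is $y_\infty$. Discard those of order greater than $8C_0wd^3$, of which there are at most $\rho'/4$. Finally, discard those whose row is not indexed by a unit $b_1$ or whose column is not indexed by a unit $b_2$. There are at most $\cE(m_1)+\cE(m_2)$ of these, since $|B_n\backslash G_n|=\prod_{s\mid n}(s+1)$. At least $\rho'/4-\cE(m_1)-\cE(m_2)$ entries $(b_1,b_2)$ remain. By \eqref{entry}, each gives an element $\nu\in\supp(f|\delta)$ with
$$\nu\equiv b_1\ (\mathrm{mod}\ m_1),\qquad\nu\equiv b_2\ (\mathrm{mod}\ m_2),\qquad\nu\leq8C_0w\,md^4r .$$
These $\nu$ form a matching, and $r\ll Z\cL^3/\rho$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{s:general}

Assume that $\cA$ meets infinitely many square classes. Fix $0<\varepsilon<\frac14$ and an integer $k\geq4/\varepsilon$. Let $X$ be large, and suppose for a contradiction that
\begin{equation}\label{sparse}
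\cA(X)<X^{3/4-\varepsilon}.
\end{equation}
Put $\cL=\log X$ and $S=X^{1/4k}$, so that $S^k=X^{1/4}$ and $S^{16}\leq X^\varepsilon$. Constants may now depend on $k$. We write $U\lesssim V$ to mean $U\leq\cL^CV$ for some constant $C$.

\subsection{The auxiliary primes}

Let $\cP_0$ be the set of primes $s\equiv1\pmod{pN}$ with $S<s\leq2S$. Fix a number field containing the coefficients of $g$ and the values of $\psi$. By Sturm's bound, the forms of weight $w$, level $N$ and character $\psi$ with $\fp$-integral coefficients in this field have only finitely many reductions. Each $T(s^2)$ with $s\in\cP_0$ maps this finite set to itself. So there is a subset $\cP\subset\cP_0$ on which $T(s^2)$ is one and the same map $T$, with
$$|\cP|\geq c_1|\cP_0|\gg S/\cL,$$
where $c_1>0$ does not depend on $X$. A positive integer $n\leq X$ has at most $4k$ prime factors in $\cP$. Call $n$ \emph{balanced} if $\leg ns$ takes each of the values $1$ and $-1$ for at least $|\cP|/4$ primes $s\in\cP$.

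\begin{lem}\label{balanced}
\begin{enumerate}[label=(\roman*)]
\item Let $n\in\cA$ be balanced. There are at least $|\cP|^2/20$ pairs $(s,s')$ of distinct primes of $\cP$, not dividing $n$, such that the $n$th coefficient of $g|R_sR_{s'}$ is non-zero.
\item The unbalanced integers up to $X$ have $O(\cL^{8k})$ distinct squarefree parts.
\item There is a balanced $n\in\cA$ with $n=O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $a_i(n)$ be the $n$th coefficient of $g|T^i$. For $s\in\cP$ we have $R_s=T(s^2)-2U(s^2)$, and \eqref{hecke} gives $a_i(s^2n)=a_{i+1}(n)-\leg nsa_i(n)$ when $s\nmid n$. With $\eta=\leg ns$ and $\eta'=\leg n{s'}$, the $n$th coefficient of $g|R_sR_{s'}$ is therefore
$$4\eta\eta'a(n)-2(\eta+\eta')a_1(n)+a_2(n).$$
Multiplying by $\eta\eta'$ and summing over the four pairs of signs gives $16a(n)\neq0$. So the expression is non-zero for some pair of signs. This pair is attained by at least $\frac{|\cP|}4\big(\frac{|\cP|}4-1\big)$ pairs $(s,s')$.

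(ii) If $n\leq X$ is unbalanced and has squarefree part $n_0$, then
\begin{equation}\label{bias}
\Big|\sum_{s\in\cP}\leg{n_0}s\Big|\geq\frac{|\cP|}2-8k\geq\frac{|\cP|}3 .
\end{equation}
Distinct $n_0$ give distinct primitive characters of conductor at most $4X$. The large sieve \cite[Theorem 7.13]{IK} bounds the sum of $|\sum_{n\leq H}z_n\chi(n)|^2$, over all primitive characters $\chi$ of conductor at most $4X$, by $(16X^2+H)\sum|z_n|^2$. Apply it to $\big(\sum_{s\in\cP}\chi(s)\big)^{8k}$, for which $H=(2S)^{8k}\ll X^2$ and $\sum|z_n|^2\ll|\cP|^{8k}$. The number of $n_0$ satisfying \eqref{bias} is $\ll X^2/|\cP|^{8k}\ll\cL^{8k}$.

(iii) Fix $J>18/c_1$. By hypothesis, we can fix elements of $\cA$ whose squarefree parts $n_1,\dots,n_J$ are such that $n_in_j$ is not a square in $\Q(\zeta_{pN})$ for $i\neq j$. By the prime number theorem in progressions, the vectors $\big(\leg{n_i}s\big)_{s\in\cP_0}$ have Gram matrix $|\cP_0|(\mathrm{Id}+o(1))$. Hence
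$$\sum_{i=1}^J\Big|\sum_{s\in\cP}\leg{n_i}s\Big|^2\leq2|\cP_0||\cP|<J\,\frac{|\cP|^2}9,$$
and \eqref{bias} fails for one of the $n_i$.
\end{proof}

\subsection{The induction}

Let $\cA_m$ be the number of $n\in\cA$ with $n\leq X$ and $m\mid n$.

\begin{claim}
For each $0\leq j\leq k$, there is a set $\cF_j$ of pairs $(m_1,m_2)$ of coprime integers, each a product of $j$ distinct primes of $\cP$, with the following properties. First, $|\cF_j|\gtrsim S^{2j}$. Second, for every pair in $\cF_j$ there is an $(m_1,m_2)$-matching $\cN$ such that
$$|\cN|\gtrsim S^j,\qquad m_1m_2\,\cN\subset\cA\cap[1,X/S^5].$$
\end{claim}

A positive integer up to $X$ is divisible by $m_1m_2$ for at most $3^{4k}$ such pairs. Thus
\begin{equation}\label{count}
\sum_{(m_1,m_2)\in\cF_j}\cA_{m_1m_2}\ll\cA(X).
\end{equation}
For $j=k$, the claim and \eqref{count} give $\cA(X)\gtrsim S^{3k}=X^{3/4}$. This contradicts \eqref{sparse} and proves the theorem.

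\begin{proof}[Proof of the claim]
For $j=0$, take the pair $(1,1)$ and $\cN=\{n\}$, with $n$ as in Lemma \ref{balanced}(iii). Assume the claim for some $j<k$.

We first note that at least half of the pairs in $\cF_j$ satisfy, with $m=m_1m_2$,
\begin{equation}\label{typical}
\cA_m\lesssim\cA(X)/S^{2j},\qquad\text{and every element of $m\cN$ is balanced.}
\end{equation}
This is clear for $j=0$. For $j\geq1$, the first condition holds for three quarters of the pairs, by \eqref{count}. The elements of $\cN$ are prime to $m$, so $m$ divides the squarefree part of every element of $m\cN$. By Lemma \ref{balanced}(ii), the second condition fails for only $O(\cL^{8k})$ pairs.

Fix a pair satisfying \eqref{typical}. By Lemma \ref{balanced}(i) and averaging, there are at least $|\cP|^2/40$ pairs $(s,s')$ of distinct primes of $\cP$, not dividing $m$, for which
$$\cN'=\{\nu\in\cN:\text{ the $m\nu$th coefficient of }g|R_sR_{s'}\text{ is non-zero}\}$$
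has at least $|\cN|/40$ elements. Fix such a pair and put $d=ss'$.

Let $1\leq b\leq S$ be an integer, which is then prime to $d$. Let $f=u_{m,d,b}|\sigma_s\sigma_{s'}$ be as in Proposition \ref{cusp}, and put $Y=\lfloor dX/(mS^5)\rfloor$. By part (ii) of that proposition, $\supp f\cap[0,Y]$ contains the $(m_1,m_2)$-matching $d\cN'$. Since $2mdY\leq32X/S\leq X$, part (iii) shows that $\supp f\cap[0,2Y]$ has at most $9\cA_m+1\leq10\cA_m$ elements. So \eqref{H} holds with
$$\rho=|\cN'|\gtrsim S^j,\qquad Z\lesssim\cA(X)/S^{2j}.$$

Apply Proposition \ref{transfer} with $\delta=(\sigma_s\sigma_{s'})^{-1}$, so that $f|\delta=u_{m,d,b}$. We have $\cE(m_i)\ll S^{j-1}$, and $\cE(m_i)=0$ if $j=0$. We obtain an $(m_1,m_2)$-matching $\cN_b$ with $|\cN_b|\gtrsim S^j$. Its elements $\nu$ satisfy $\nu\equiv b\pmod d$ and $md\nu\in\cA$, and by \eqref{sparse},
$$md\nu\lesssim\frac{m^2d^5Z}\rho\lesssim S^{j+10}\cA(X)\leq S^9X^{1-\varepsilon}\leq X/S^7 .$$
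Hence $md\nu\leq X/S^5$ for large $X$.

The integers $1\leq b\leq S$ are distinct modulo $s$ and distinct modulo $s'$. Therefore $\bigcup_b\cN_b$ is an $(m_1s,m_2s')$-matching with $\gtrsim S^{j+1}$ elements. Let $\cF_{j+1}$ be the set of the pairs $(m_1s,m_2s')$ obtained in this way. Each arises at most $k^2$ times, so $|\cF_{j+1}|\gg|\cF_j||\cP|^2\gtrsim S^{2j+2}$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

We prove Theorem \ref{local}. Theorem \ref{main} is the case $\Sigma^+=\Sigma^-=\emptyset$.

Let $\cD=\cD(\ell,p,\Sigma^+,\Sigma^-)$, and let $g=\sum a(n)q^n$ be the form of Proposition \ref{form}. Let $g_{\Sigma^+,\Sigma^-}$ be obtained by keeping the terms with $\leg nr=\pm1$ for all $r\in\Sigma^\pm$. It is a linear combination of iterated quadratic twists of $g$. So it is a cusp form of weight $\frac32$ with the same character, of a level $N$ divisible only by $2$, $\ell$ and the primes of $\Sigma^+\cup\Sigma^-$. Let $\cA$ be the set attached to it as in Theorem \ref{general}. By Proposition \ref{form}(i),
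\begin{equation}\label{support}
\text{every $n\in\cA$ is a square, or is $\Delta f^2$ with $\Delta\in\cD$ and $f\in\Z$.}
\end{equation}
If $s\nmid pNn$ and $n$ satisfies the local conditions, then by \eqref{hecke} the $n$th coefficient of $g_{\Sigma^+,\Sigma^-}|R_s$ is
\begin{equation}\label{Rs}
\chi(s)\leg nss\,a(n)-a(s^2n).
\end{equation}

\subsection{Non-emptiness}

Let $s\notin\Sigma^+$ be a good prime. There are infinitely many of them, by Dirichlet's theorem. For the form $g_{\Sigma^+,\emptyset}$ and $n=1$, Proposition \ref{form}(iii) shows that \eqref{Rs} equals $-\chi(s)(s-1)\log_{\ell,p}(s)\neq0$. By Lemma \ref{oneprime}, this form has a non-zero coefficient at some $n$ with $\leg ns=-1$. By \eqref{support}, $\cD(\ell,p,\Sigma^+,\{s\})$ is non-empty, and hence so is $\cD(\ell,p,\Sigma^+,\emptyset)$.

\subsection{Proof of (i) and (iii)}

Let $\Sigma^\pm$ be arbitrary, and let $\Delta_0\in\cD$. As $p\geq5$, the primes $s\equiv-1\pmod p$ have density less than $\frac12$. So there are infinitely many primes $s\nmid pN$ with $\leg{\Delta_0}s=-1$ and $s\not\equiv-1\pmod p$. For such an $s$ and $n=\Delta_0$, Proposition \ref{form}(ii) shows that \eqref{Rs} equals $-2\chi(s)(s+1)a(\Delta_0)\neq0$. By Lemma \ref{oneprime}, $s$ exactly divides an element of $\cA$. Hence $\cA$ meets infinitely many square classes.

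Now (iii) follows from Lemma \ref{KO} and \eqref{support}. By \eqref{support} we also have
$$\cA(X)\leq\sqrt X\,\Big(1+\sum_{\Delta\in\cD,\ \Delta\leq X}\frac1{\sqrt\Delta}\Big),$$
so (i) follows from Theorem \ref{general}.

\subsection{Proof of (ii)}

Put $F(x)=\log\cD(e^x)$. This function is non-decreasing, and $F(x)\leq x$. Fix $\kappa$ with $\beta-\frac12<\kappa<\frac14$. Split the sum in (i), for $X=e^x$, into the ranges $e^{y-1}<\Delta\leq e^y$ with $y=x,x-1,\dots$. We find, for every large $x$, some $y\leq x$ with
$$F(y)\geq\kappa x+y/2 .$$
Since $F(y)\leq y$, we have $y\geq2\kappa x$.

Call $x$ \emph{deficient} if $F(x)<\beta x$. Let $x$ be large and deficient, and put $z=(\kappa x+y/2)/\beta$. Then $z<x$, that is, $y<cx$ with $c=2(\beta-\kappa)<1$. No point of $[y,z]$ is deficient. Because $\kappa>\beta-\frac12$, the ratio $(z-y)/(x-y)$ increases with $y/x$. Evaluating it at $y=2\kappa x$ gives
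$$\frac{z-y}{x-y}\geq\mu:=\frac{2\kappa}{1-2\kappa}\Big(\frac1\beta-1\Big).$$
Note that $0<\mu<1$. Let $H(x)$ be the measure of the set of non-deficient points of $[0,x]$, minus $\mu x$. The function $H$ is continuous. We have shown that for every large deficient $x$ there is $y<cx$ with $H(y)\leq H(x)$.

Let $x_0$ be the least point at which $H$ attains its minimum on an interval $[0,x_1]$. If $x_0>0$, it is a limit of deficient points, since otherwise $H$ would be strictly increasing just to the left of $x_0$. If $x_0$ were large, the corresponding points $y$ would accumulate at a point of $[0,cx_0]$ where the minimum is also attained. This is impossible, so $x_0$ is bounded independently of $x_1$. Hence $H$ is bounded below, and the set of $X$ with $\cD(X)\geq X^\beta$ has lower logarithmic density at least $\mu$. Letting $\kappa$ tend to $\frac14$ proves (ii). \qed

\section{Proof of Corollary \ref{bsd}}

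We use a result of Lecouturier and Wang, in the form stated in \cite[\S5]{LM}. Let $\Delta>1$ be a fundamental discriminant prime to $5$, with $\leg\Delta{11}=1$ and $5\nmid h^-_{11}(\Delta)$. Then $\Sel_5(E^{(\Delta)}/\Q)=0$, and the $5$-part of the BSD conjecture holds for $E^{(\Delta)}/\Q$. So the set of the corollary contains $\cD(11,5,\emptyset,\{5\})$, and by Theorem \ref{local} it is enough to exhibit one element of the latter.

Take $\Delta=12$. We have $\leg{12}{11}=1$, $\leg{12}5=-1$ and $h(12)=1$. The unit $\epsilon_{12}=2+\sqrt3$ is congruent to $7$ modulo the prime $(11,\sqrt3-5)$, whereas the non-zero fifth powers modulo $11$ are $\pm1$. By Lemma \ref{criterion}, $12\in\cD(11,5,\emptyset,\{5\})$. \qed

\end{document}
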